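# Rank rigidity for Hadamard manifolds with full limit set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the rank rigidity conjecture of Ballmann and Buyalo for Riemannian manifolds. A Hadamard manifold of rank at least two whose isometry group has full limit set is a Riemannian product or a symmetric space. No recurrence, discreteness or lower curvature bound is assumed. We also show that some hypothesis beyond completeness is needed: in every dimension $n\ge5$ there is an irreducible, non-symmetric Hadamard manifold of rank at least $n-3$. For real-analytic metrics we prove rank rigidity without any isometries, provided the Tits boundary has dimension less than $n-1$.

## 1. Introduction

Throughout, $H$ is a Hadamard manifold of dimension $n$, that is, a complete, simply connected, smooth Riemannian manifold of nonpositive curvature. The *rank* of a geodesic is the dimension of its space of parallel Jacobi fields. The rank $k$ of $H$ is the least rank of a geodesic. Geodesics of rank $k$, and their tangent vectors, are called *regular*.

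We call $H$ *rigid* if it is a nontrivial Riemannian product or a symmetric space of rank at least two. The *limit set* $\Lambda\subset\partial_\infty H$ is the set of accumulation points at infinity of an orbit of $\operatorname{Isom}(H)$.

### Known results

Suppose $k\ge2$. Then $H$ was known to be rigid in the following cases.

- $H$ has bounded curvature and a quotient of finite volume (Ballmann [B1] and Burns–Spatzier [BuSp], building on [BBE]).
- More generally, $\operatorname{Isom}(H)$ satisfies the *duality condition*: the geodesics that are recurrent modulo isometries are dense (Eberlein–Heber [EH]). Watkins [W] extended this to manifolds without focal points.
- $H$ is homogeneous (Heber [He]).
- $n=3$ (Bettiol–Schmidt [BeSc], who need no curvature assumption).
- Every geodesic lies in a $k$-flat, some $k$-flat is periodic, and the Tits boundary $\partial_TH$ has dimension $k-1$ (Stadler [St1], for CAT(0) spaces; see also [St2]).

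The duality condition implies that the limit set is full. The converse fails, for instance for a transitive solvable group of isometries of hyperbolic space. Ballmann and Buyalo [BBu] conjectured that a full limit set suffices. We quote the formulation in [St1].

**Conjecture.** Let $X$ be a locally compact, geodesically complete CAT(0) space with a group of isometries whose limit set is $\partial_\infty X$. If $\partial_TX$ has diameter $\pi$, then $X$ is a symmetric space or Euclidean building of rank at least two, or a nontrivial product.

To my knowledge this was open for Riemannian manifolds, even for those with cocompact isometry group. Nor do I know of an earlier example of a non-rigid Hadamard manifold of higher rank. The problem of weakening the compactness assumption is recorded as open by Berndt and Samiou [BeSa]. Among singular spaces, non-rigid examples of Tits diameter $\pi$ are due to Ballmann and Brin [BBr].

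### New results

**Theorem A.** *Let $H$ have rank at least two. If $\Lambda=\partial_\infty H$, then $H$ is rigid. It suffices that the interior of $\Lambda$ contain an endpoint of one regular geodesic.*

If $\partial_TH$ has diameter $\pi$, then every geodesic bounds a flat half-plane [BH, II.9.21], so $k\ge2$. Thus Theorem A proves the conjecture for Riemannian manifolds. It contains the theorems of Eberlein–Heber and Heber.

Theorem A follows from a statement that involves no group. For $o\in H$ and an open ball $D$ of radius less than $\pi/2$ in the unit sphere $S_oH$, put
$$\mathcal C(o,D)=\{\exp_o(tv): v\in D,\ t>0\}.$$
Let $\mathrm{RH}(m)$ be the Radon–Hurwitz number: $\mathrm{RH}(m)=8a+2^b$ if $m$ is an odd multiple of $2^{4a+b}$ with $0\le b\le3$.

**Theorem B.** *Suppose $2\le k<n$, and let $\mathcal U$ be a nonempty open set of regular unit vectors. Then there is a cone $\mathcal C=\mathcal C(o,D)$ with $D\subset\mathcal U$ for which one of the following holds.*

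1. *The holonomy group of $\mathcal C$ is not transitive on the unit sphere.*
2. *The map $\exp_o$ is bi-Lipschitz from the Euclidean cone over $D$ onto $\mathcal C$, and $k\le\mathrm{RH}(n-k)$.*

**Corollary C.** *Let $H$ be real-analytic of rank $k\ge2$. If $\dim\partial_TH<n-1$, then $H$ is rigid. The same holds if $k<n$ and $k>\mathrm{RH}(n-k)$. In particular $H$ is rigid if $n-k$ is odd, if $k>n/2$, or if $n=5$.*

Here $\dim$ is Kleiner's geometric dimension, which equals the supremum of the topological dimensions of compact subsets [Kl].

**Theorem D.** *For every $n\ge5$ there is a smooth Hadamard $n$-manifold of bounded curvature and rank at least $n-3$ that has holonomy group $\mathrm{SO}(n)$ and is not symmetric.*

So in dimension five, rank rigidity without a group is true for analytic metrics and false for smooth ones.

We do not treat the conjecture for singular spaces. We also leave open whether alternative 2 of Theorem B can be dropped, and whether Theorem D has an analogue in dimension four.

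### Method

One step uses the idea of Francaviglia and Lafont [FL] that flatness at large scale, even in a bi-Lipschitz sense, forces exact parallel Jacobi fields. The second variation of distance is a sum of nonnegative terms, and convexity forces these terms to vanish in the limit. Isometries serve only to bring a distant configuration back to the base point.

Lemma 2.1, which also combines convexity with second variation, shows that parallel Jacobi fields propagate across a flat. This replaces recurrence and leads to alternative 1. In Section 6 the idea of [FL] turns the bi-Lipschitz cone of alternative 2 into a parallel vector field. The passage from a first integral to the Berger–Simons theorem follows Ballmann [B1].

## 2. Regular geodesics lie in flats

We use the convention $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$. For $0\ne v\in T_pH$, let $\gamma_v$ be the geodesic with initial velocity $v$. Let $\mathcal F(v)\subset T_pH$ be the space of initial values of parallel Jacobi fields along $\gamma_v$. The following facts are standard; see [B2].

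**(F1)** If $\langle R(a,b)b,a\rangle=0$, then $R(a,b)b=R(b,a)a=0$.

**(F2)** For a Jacobi field $Y$, the norm $|Y|$ is convex, and
$$\tfrac12(|Y|^2)''=I(Y):=|Y'|^2-\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle\ge|Y'|^2 .$$
A Jacobi field that is bounded on $\mathbb R$ is parallel. If $Y(0)=0$, then $|Y(t)|\ge t|Y'(0)|$ for $t\geq 0$. There is a unique Jacobi field with given values at two points. There is a unique *stable* Jacobi field, meaning one bounded on $[0,\infty)$, with given value at $0$.

**(F3)** A convex function on $\mathbb R^k$ that is bounded above on one ray is nonincreasing on every ray with the same direction.

**(F4)** The union $P(v)$ of the geodesics parallel to $\gamma_v$ is closed and convex, and any two of these geodesics bound a flat strip. Write $v_q$ for the velocity at $q\in P(v)$ of the parallel through $q$. Then $P(v)\subset\exp_q\mathcal F(v_q)$.

**(F5)** Busemann functions are convex and $C^2$, with $\nabla^2b(e,e)=-\langle Y'(0),e\rangle=\int_0^\infty I(Y)$. Here $Y$ is the stable Jacobi field with $Y(0)=e$ along the unit speed ray to the center of $b$ [HI].

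**Lemma 2.1.** *Let $c:[0,1]\to P(v)$ be a geodesic segment and $Y$ a Jacobi field along $c$. If $Y(t)\in\mathcal F(v_{c(t)})$ for $t=0$ and $t=1$, then this holds for all $t\in[0,1]$.*

*Proof.* Assume $|v|=1$. Put $b_\pm(q)=\lim_{t\to\infty}\big(d(q,\gamma_v(\pm t))-t\big)$ and $b=b_++b_-$. The function $b$ is convex, nonnegative and $C^2$, and it vanishes on $P(v)$.

By (F5), at $q\in P(v)$ we have $\nabla^2b(e,e)=\int_{-\infty}^\infty I(Z)$. Here $Z$ is the bounded field along $\gamma_{v_q}$ that has value $e$ at $q$ and is Jacobi on each half-line. Hence $\nabla^2b(e,e)=0$ exactly when $e\in\mathcal F(v_q)$.

Let $c_s$ be a variation of $c$ through geodesics with variation field $Y$. Since $b$ and $db$ vanish along $c$,
$$\nabla^2b(Y(t),Y(t))=\lim_{s\to0}2\,b(c_s(t))/s^2 .$$
So the left side is a nonnegative convex function of $t$. It vanishes at both endpoints, hence identically. ∎

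For $L>0$ consider the nonnegative quadratic form
$$Q_v(a)=-\int_{-L}^L\langle R(a(t),\dot\gamma_v)\dot\gamma_v,a(t)\rangle\,dt,$$
where $a(t)$ is the parallel extension of $a$. If $v_0$ is regular and $L$ is large, then $\ker Q_{v_0}=\mathcal F(v_0)$. For $v$ near $v_0$, the kernel of $Q_v$ has dimension at most $k$ and contains $\mathcal F(v)$, so the two are equal. Thus the regular vectors form an open set, on which $\mathcal F$ is a smooth vector bundle.

**Proposition 2.2.** *If $v$ is regular, then $F(v):=\exp\mathcal F(v)$ is a complete, totally geodesic, flat submanifold.*

*Proof.* The first step is the local argument of [BBE]. Let $p$ be the foot point of $v$. Take a smooth frame of $\mathcal F$ near $v$ and lift it to horizontal vector fields on $TH$. Along an integral curve $v(s)$ of one of these, the variation field of the geodesics $\gamma_{v(s)}$ is a parallel Jacobi field. So these geodesics are parallel to each other.

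Composing the $k$ flows and projecting to $H$, we get a map from a neighborhood of $0\in\mathbb R^k$ into $P(v)\subset F(v)$. Its differential at $0$ is an isomorphism onto $\mathcal F(v)$. Hence $P(v)$ coincides with $F(v)$ near $p$.

Now let $p\neq q\in P(v)$. Choose an interior point $q'$ of the segment $pq$ so close to $p$ that $v_{q'}$ is regular. Apply Lemma 2.1 to Jacobi fields along $pq$ that vanish at $p$. This gives an injection $\mathcal F(v_q)\to\mathcal F(v_{q'})$, so $v_q$ is regular. By the first step, $P(v)=P(v_q)$ is a $k$-dimensional submanifold near each of its points. Being closed and convex, it is complete and totally geodesic, and it equals $F=F(v)$.

Let $v'\in T_qF$ be close to $v_q$. The form $Q_{v'}$ splits over $T_qF\oplus(T_qF)^\perp$, and by continuity it is positive definite on the second summand. Therefore $\mathcal F(v')=T_qF$. So $R(a,v')v'=0$ for all $a\in T_qF$ and an open set of $v'\in T_qF$. It follows that $F$ is flat. ∎

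## 3. Jacobi fields along a flat

From now through Section 5 we assume $2\le k<n$ and put $m=n-k$. Let $F=F(v)$ with $v$ regular. Identify $F$ with $\mathbb R^k$, and vectors of $\mathbb R^k$ with constant vector fields. Let $N$ be the normal bundle of $F$. Define endomorphisms of $N$ by $A_{wz}e=R(w,e)z$. The curvature symmetries give
$$A_{wz}^*=A_{zw},\qquad A_{ww}\ge0,\qquad A_{wz}-A_{zw}=R(w,z)|_N .$$

Let $V$ be the space of smooth sections of $N$ that are Jacobi fields along every line of $F$. By polarization and the Ricci identity, these are the solutions of
$$\nabla_w\nabla_zJ=A_{wz}J\qquad(w,z\in\mathbb R^k).\tag{1}$$
For $J\in V$, the function $|J|$ is convex on $F$. Put $V_x=\{J\in V:J(x)=0\}$, and define $B_u:V_x\to N_x$ by $B_uJ=\nabla_uJ(x)$.

For $0\ne u\in\mathbb R^k$ put $E(u)_x=\mathcal F(u_x)\cap N_x$, so that $\mathcal F(u_x)=T_xF\oplus E(u)_x$. Call a subbundle of $N$ *invariant* if it is parallel and preserved by all $A_{wz}$.

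**Lemma 3.1.** *$E(u)$ is an invariant subbundle. For $e\in E(u)$ and $w\in\mathbb R^k$,*
$$A_{uw}e=A_{wu}e=0,\qquad R(u,e)e=0.\tag{2}$$

*Proof.* Write $E=E(u)$. By Lemma 2.1, a normal Jacobi field along a line of $F$ that lies in $E$ at two points lies in $E$ between them. Given $x\ne x'$, apply this to fields that lie in $E$ at $x$ and vanish at a point beyond $x'$. We get $\dim E_{x'}\ge\dim E_x$. So the dimension is constant.

Along the segment $x+tw$, $0\le t\le1$, consider the Jacobi fields with $Y(0)=0$ and $Y(1)\in E$. For $t>0$ their values span $E_{x+tw}$. Since $Y''(0)=0$, we have $Y(t)/t=Y'(0)+O(t^2)$ in a parallel frame. As $E$ is a closed subset of $N$, the vectors $Y'(0)$ lie in $E_x$, and they span it. Thus in a parallel frame the orthogonal projection onto $E_{x+tw}$ changes by $O(t^2)$. This holds for all $x$ and $w$, so $E$ is parallel along every line. Hence it is a smooth parallel subbundle.

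It follows that $R(w,z)$ preserves $E$. Every $e\in E_x$ is the value at $x$ of a Jacobi field in $E$ along a segment through $x$ in direction $w$, and then $A_{ww}e=Y''\in E$. So all $A_{wz}$ preserve $E$.

Finally, $w+se\in\mathcal F(u_x)$ for all $s$, so $R(u,w+se)(w+se)=0$ by (F1). The coefficient of $s^2$ gives $R(u,e)e=0$. The coefficient of $s$ gives $2A_{uw}=A_{wu}=A_{uw}^*$ on $E$. An operator $M$ with $2M=M^*$ is zero. ∎

We call the direction $u$ *regular* if $E(u)=0$, and *singular* otherwise.

Let $v(s)$ be a smooth curve of regular vectors with $F(v(0))=F$. A smooth choice of orthonormal bases of $\mathcal F(v(s))$, followed by the exponential map, gives isometries $\phi_s:\mathbb R^k\to F(v(s))$. The field $Y=\partial_s\phi_s|_{s=0}$ is Jacobi along every line, and so are its tangential and normal parts. Therefore $Y=Y^\top+J$ with $J\in V$ and $Y^\top$ affine. If $\theta\in\operatorname{End}(\mathbb R^k)$ is the linear part of $Y^\top$, then
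$$\nabla_wY=\theta w+\nabla_wJ.\tag{3}$$

**Lemma 3.2.** *If $\ell\subset F$ is a line with regular direction, then restriction is an isomorphism from $V$ to the space of Jacobi fields along $\ell$ that are normal to $F$.*

*Proof.* Every Jacobi field along $\ell$ comes from a variation through geodesics, and these are regular. The construction above therefore gives surjectivity. If $J\in V$ vanishes on $\ell$, then by (F3) $|J|$ is constant on every parallel line. On each such line $J$ is then a parallel Jacobi field normal to $F$, so it is zero. ∎

We record some consequences.

- We have $\dim V=2m$, every evaluation map $V\to N_x$ is onto, and $\dim V_x=m$.
- For regular $u$, the map $B_u$ is invertible and $V=V_x\oplus V_{x+u}$. So every nonempty open subset of $F$ contains points $x,x'$ with $V=V_x\oplus V_{x'}$.
- The element of $V$ with given value and given $v$-derivative at the foot point of $v$ depends smoothly on $v$. This is because it is obtained by differentiating a smooth family of flats.
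- If $E$ is invariant, so is $E^\perp$. Then $V=V_E\oplus V_{E^\perp}$, where $V_E$ consists of the elements with values in $E$. This splitting is compatible with the spaces $V_x$ and the maps $B_u$.

**Lemma 3.3.** *For $u\ne0$ we have $V_{E(u)}=\{J\in V:\nabla_uJ=0\}$. Moreover $\nabla_uJ\perp E(u)$ for every $J\in V$, and $\ker B_u=V_x\cap V_{E(u)}$.*

*Proof.* Write $E=E(u)$. If $\nabla_uJ=0$, then $J\in V_E$ by definition.

Conversely, let $J,K\in V_E$. By (1) and (2), the sections $\nabla_uJ$ and $\nabla_uK$ are parallel on $F$. Also $\nabla_u$ and $\nabla_w$ commute on sections of $E$, so
$$\nabla_u(A_{ww}J)=\nabla_w\nabla_w\nabla_uJ=0.$$
Hence $\langle A_{ww}J,K\rangle$ is affine along lines of direction $u$, with slope $\langle A_{ww}J,\nabla_uK\rangle$. For $J=K$ this function is nonnegative, so it is constant along these lines. By polarization the slope vanishes for all $J,K$. The values of the fields $J$ span $E$, so $A_{ww}\nabla_uK=0$. Taking $w$ regular gives $\nabla_uK\in E(w)=0$.

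The second assertion follows from $V=V_E\oplus V_{E^\perp}$. If $J\in\ker B_u$, then $J$ vanishes on the line $x+\mathbb Ru$, so $\nabla_uJ=0$ by (F3) and (F2). This gives the third. ∎

## 4. Flats with singular directions

In this section, $\mathcal U$ is a nonempty open set of regular unit vectors such that $F(v)$ has a singular direction for every $v\in\mathcal U$.

**Proposition 4.1.** *After shrinking $\mathcal U$, there are a smooth function $f$ on $\mathcal U$ and nonzero vectors $a(v)\in\mathcal F(v)\cap v^\perp$ such that, for every smooth curve $v(s)$ in $\mathcal U$,*
$$\frac d{ds}f(v(s))=\langle a(v(s)),\nabla_sv\rangle.\tag{4}$$

*Proof.* **Step 1: a smooth choice of singular subspace.** For $u\in\mathcal F(v)$ put $T_u=B_uB_v^{-1}$, taken at the foot point of $v$. This endomorphism of $\mathcal F(v)^\perp$ is linear in $u$ and smooth in $v$. For $u\neq0$ its kernel is the fiber of $E(u)$, by Lemma 3.3. In local frames we obtain a smooth map
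$$T:\mathcal U\to\operatorname{Hom}(\mathbb R^k,\operatorname{End}\mathbb R^m).$$
Its image lies in the semialgebraic set $\mathcal X$ of linear families for which $T_u$ is singular for some $u\ne0$.

For each family in $\mathcal X$, choose a subspace $\Sigma$ of largest possible dimension such that $\bigcap_{u\in\Sigma}\ker T_u\ne0$. This choice can be made semialgebraically [vdD, Ch. 6]. A semialgebraic map is smooth on each piece of some finite partition of its domain into submanifolds [BCR]. Apply this to the orthogonal projections onto $\Sigma$ and onto the common kernel. The preimages of the pieces under $T$ are finitely many locally closed sets covering $\mathcal U$, so one of them has interior.

After shrinking $\mathcal U$, we thus have nonzero subspaces $\Sigma(v)\subset\mathcal F(v)$ and nonzero invariant subbundles
$$E=\bigcap_{0\ne u\in\Sigma(v)}E(u)$$
over $F(v)$, both smooth in $v$. By maximality,
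$$E\cap E(z)=0\quad\text{for }z\notin\Sigma(v).\tag{5}$$

Choose orthonormal frames of $\mathcal F$ over $\mathcal U$ in which $\Sigma(v)$ is a fixed subspace $\Sigma\subset\mathbb R^k$. By (3), each $X\in T_v\mathcal U$ determines $J^X\in V$ and $\theta^X\in\operatorname{End}(\mathbb R^k)$, both linear in $X$. The map $X\mapsto J^X$ is onto. Call $X$ *good* if $\theta^X\Sigma\subset\Sigma$. The good vectors form a linear subspace, and we will show that every $X$ is good.

**Step 2: curvature detects $\Sigma$.** Let $\Omega$ be the set of $x\in F$ at which some $A_{ww}$ is nonzero on $E_x$. It is open. It is nonempty, since otherwise $E\subset E(v)=0$. We claim:
$$\text{if }x\in\Omega\text{ and }A_{zz}|_{E_x}=0,\text{ then }z\in\Sigma.\tag{6}$$

Apply the Ricci identity to $\nabla_cJ$ for $J\in V_x$ and use (1). At $x$ this gives
$$(A_{ab}-A_{ba})B_c=A_{bc}B_a-A_{ac}B_b\qquad(a,b,c\in\mathbb R^k).$$
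Restrict this identity to $V_x\cap V_E$. Suppose that $A_{zz}|_{E_x}=0$ and $z\notin\Sigma$. By (5) and Lemma 3.3, $B_z$ maps $V_x\cap V_E$ isomorphically onto $E_x$.

The choice $(a,b,c)=(w,z,z)$ gives $2A_{wz}=A_{zw}$ on $E_x$, so both vanish there. The choice $(w,z,w)$ then gives $A_{ww}=0$ on $E_x$. As $w$ is arbitrary, $x\notin\Omega$. This proves (6).

**Step 3: a criterion.** Let $x\in\Omega$ and suppose $J^X(x)=0$. We claim that $X$ is good provided
$$\langle R(w,e)e,\nabla_uJ^X(x)\rangle=0\quad\text{for all }u\in\Sigma,\ w\in\mathbb R^k,\ e\in E_x.\tag{7}$$

Take a curve $v(s)$ with initial velocity $X$, and let $\phi_s$ and $Y$ be as in (3). The curve $c(s)=\phi_s(x-sY^\top(x))$ has $\dot c(0)=0$. Along $c$ put $u_s=d\phi_s(u)$, and choose a smooth field $e_s$ with $e_0=e$ lying in the bundle $E$ of $v(s)$. By (2), $R(u_s,e_s)e_s=0$. Differentiating covariantly at $s=0$ gives
$$R(\dot u,e)e+R(u,\dot e)e+R(u,e)\dot e=0,\qquad \dot u=\theta^Xu+\nabla_uJ^X(x).$$

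Take the inner product with $w$. The last two terms give $-\langle A_{wu}e,\dot e\rangle$ and $-\langle A_{uw}e,\dot e\rangle$, which vanish by (2). Hence $\langle R(w,e)e,\dot u\rangle=0$. Put $z=\theta^Xu$ and $w=z$. By (7), $\langle R(z,e)e,z\rangle=0$ for all $e\in E_x$. So $z\in\Sigma$ by (F1) and (6). This proves the claim.

In particular, *$X$ is good whenever $J^X\in V_E$*. Indeed, pick $x,x'\in\Omega$ with $V=V_x\oplus V_{x'}$. Write $X=X_1+X_2$ with $J^{X_1}\in V_x\cap V_E$ and $J^{X_2}\in V_{x'}\cap V_E$. By Lemma 3.3, $\nabla_uJ^{X_i}=0$ for $u\in\Sigma$, so the criterion applies to both summands.

**Step 4: an invariance property.** We claim that for $0\ne u\in\Sigma$, $w\in\mathbb R^k$ and $e\in E_x$,
$$R(w,e)e\in T_xF\oplus E(u)_x.\tag{8}$$

Choose a smooth vector field $X$ near $v$ such that $J^X\in V_E$ everywhere and $J^{X(v)}(x)=e$. Let $v(s)$ be its integral curve through $v$, with associated $\phi_s,J_s,\theta_s$. By Step 3, each $\theta_s$ preserves $\Sigma$. So the solution of $\dot u(s)=-\theta_su(s)$ with $u(0)=u$ stays in $\Sigma$.

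Consider the geodesics $t\mapsto\phi_s(x+tu(s))$. By (3) and Lemma 3.3, their variation field has $t$-derivative
$$\theta_su(s)+\dot u(s)+\nabla_{u(s)}J_s=0 .$$
So these geodesics are parallel to each other. Thus $P=P(u_x)$ contains the curve $s\mapsto\phi_s(x)$, as well as $F$.

The closed convex set $P$ is the closure of its relative interior $P^\circ$, which is a smooth totally geodesic submanifold [CG, Theorem 1.6]. Fix $q_0\in P^\circ$. Then $M=\exp(T_{q_0}P^\circ)$ is a smooth submanifold that contains $P$ and has $P^\circ$ as an open subset. For $q\in P^\circ$, the space $T_qM$ is closed under $(a,b,c)\mapsto R(a,b)c$, and it lies in $\mathcal F(u_q)$ by (F4). By continuity both statements hold at $x$. The space $T_xM$ contains $T_xF$ and $\partial_s\phi_s(x)|_{s=0}$, hence also $e$. This proves (8).

**Step 5: conclusion.** For every $J\in V$, the vector $\nabla_uJ$ is orthogonal to $TF\oplus E(u)$, by Lemma 3.3. So (8) shows that (7) always holds. Splitting $X$ according to $V=V_x\oplus V_{x'}$ with $x,x'\in\Omega$, we see that every $X$ is good.

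Let $u_1,\dots,u_d$ be the orthonormal frame of $\Sigma(v)$ that corresponds to a fixed orthonormal basis of $\Sigma$. Let $\pi$ be the orthogonal projection onto $\Sigma(v)$, and put
$$f(v)=\tfrac12|\pi v|^2=\tfrac12\sum_i\langle v,u_i\rangle^2.$$
Along any curve in $\mathcal U$ we have shown that $\nabla_su_i\in\Sigma(v)\oplus\mathcal F(v)^\perp$. Since $\langle\nabla_su_i,u_j\rangle$ is skew in $i,j$, it follows that $\frac d{ds}f=\langle\pi v,\nabla_sv\rangle$. This is (4) with $a(v)=\pi v-|\pi v|^2v$.

Since $v$ is regular, $v\notin\Sigma(v)$. So $a(v)\ne0$ wherever $\pi v\ne0$. If $v$ moves within the unit sphere of $\mathcal F(v)$, the flat does not move. Then $J^X=0$ and $\nabla_su_i\in\Sigma(v)$, so $\Sigma(v)$ stays fixed. Therefore $\pi v$ does not vanish identically, and we shrink $\mathcal U$ once more. ∎

**Proposition 4.2.** *There is a cone $\mathcal C(o,D)$ with $D\subset\mathcal U$ whose holonomy group is not transitive on the unit sphere.*

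*Proof.* The geodesic flow of $H$ is free and proper, so we may assume that each orbit meets $\mathcal U$ in a connected set. By (4), $f$ then extends to a smooth flow-invariant function on the union $\mathcal W$ of the orbits through $\mathcal U$.

Let $a(t)$ be the parallel Jacobi field along $\gamma_v$ with $a(0)=a(v)$. For every Jacobi field $Y$ along $\gamma_v$, the function $\langle a(t),Y'(t)\rangle$ is constant. Hence (4) holds on all of $\mathcal W$, with $a(\dot\gamma_v(t))=a(t)$. In particular, $f$ is constant along parallel vector fields that stay in $\mathcal W$.

For $v\in\mathcal W\cap S_pH$, let $\mathfrak g_v$ be the space of those $G\in\mathfrak{so}(T_pH)$ whose linear vector field on $S_pH$ annihilates $f$ near $v$. These spaces have three properties.

- $\mathfrak g_{v'}\supset\mathfrak g_v$ for $v'\in S_pH$ near $v$, because $\mathfrak g_v$ is finite-dimensional.
- If $v(s)$ is a parallel field in $\mathcal W$, then parallel transport carries $\mathfrak g_{v(0)}$ onto $\mathfrak g_{v(s)}$.
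- $\mathfrak g_v$ contains every $R(y,z)$. Indeed, the horizontal lifts of vector fields $y,z$ annihilate $f$. Hence so does their bracket, whose vertical part is the linear field $-R(y,z)$.

By the first two properties, $\dim\mathfrak g_v$ is lower semicontinuous and flow-invariant. Replace $\mathcal W$ by the open invariant subset where this dimension is maximal. Then $\mathfrak g_v$ is locally constant on each $\mathcal W\cap S_pH$. Together with the second property, this shows that $\mathfrak g_{v(s)}$ is parallel along every smooth curve $v(s)$ in $\mathcal W$.

Choose a small ball $D\subset\mathcal U\cap\mathcal W\cap S_oH$. The radial unit field $\nu$ on $\mathcal C=\mathcal C(o,D)$ takes values in $\mathcal W$. So $x\mapsto\mathfrak g_{\nu(x)}$ is a parallel subbundle of $\mathfrak{so}(T\mathcal C)$ that contains all curvature operators. By the Ambrose–Singer theorem it contains the holonomy algebra of $\mathcal C$. By (4), $\mathfrak g_\nu\nu$ is orthogonal to the nonzero vector $a(\nu)\in\nu^\perp$. Hence the holonomy orbit of $\nu$ is not the whole sphere. ∎

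## 5. Flats without singular directions

In this section $F=F(v_0)$ has no singular direction, where $v_0\in S_oH$ is regular. We take $o$ as the origin $0$ of $F$ and fix a norm on $V$. The letter $C$ denotes constants that may change from line to line.

For $u\ne0$, let $V^s(u)$ be the space of $J\in V$ that are bounded on the ray $\mathbb R_+u$. By Lemma 3.2 and (F2), it has dimension $m$, and
$$V=V^s(u)\oplus V_0=V^s(u)\oplus V^s(-u).$$
If $J\in V_x$, then $|J|$ is nonincreasing on the segment from $0$ to $x$. By compactness of the Grassmannian, it follows that
$$V_x\to V^s(u)\quad\text{as }|x|\to\infty\text{ and }x/|x|\to u/|u|.\tag{9}$$

Our first goal is to show that $V^s(u)$ and $V^s(u')$ are transverse whenever $u,u'$ are linearly independent. Consider the Wronskian
$$\omega_{x,w}(J,K)=\langle\nabla_wJ,K\rangle(x)-\langle J,\nabla_wK\rangle(x).$$
It is constant along lines of direction $w$, so $\omega(J,K)$ is a Killing 1-form on $F$. Fix a 2-plane through $0$ with orthonormal coordinates $x_1,x_2$. On this plane
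$$\omega=\omega_1\,dx_1+\omega_2\,dx_2+\rho\,(x_1\,dx_2-x_2\,dx_1),\tag{10}$$
where $\omega_1,\omega_2,\rho$ are constant alternating forms on $V$.

By Lemma 3.2, $\omega_{x,w}$ is nondegenerate for $w\ne0$, and $V_x$ is Lagrangian for it. Thus $a\omega_1+b\omega_2+c\rho$ is nondegenerate for all real $a,b,c$ with $(a,b)\ne(0,0)$.

Elements of $V^s(u)$ are bounded on every ray of direction $u$, by (F3). Their derivatives along such a ray are square integrable, by (F2). So $V^s(u)$ is Lagrangian for $\omega_{x,u}$ for every $x$. In particular, $\rho$ vanishes on $V^s(u)$ for $u$ in our plane.

For $x\ne0$, let $\Pi_x$ be the projection of $V$ onto $V_0$ with kernel $V_x$. It is smooth in $x$, and by (9) it is bounded on $\{|x|\ge1\}$. Write $J_x=J-\Pi_xJ\in V_x$.

**Lemma 5.1.** *The element $K=(\partial_w\Pi)_xJ$ is the unique element of $V_0$ with $K(x)=\nabla_wJ_x(x)$. Moreover,*
$$\|K\|\le C|x|^{-2}\,\|\omega_{x,w}(J_x,\cdot)\|.$$

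*Proof.* The first statement follows by differentiating the identity $J_x(x)=0$. It gives $|K(x)|^2=\omega_{x,w}(J_x,K)$. At the origin, $B_u$ is invertible for every unit vector $u$. So (F2) gives $|K(x)|\ge C^{-1}|x|\,\|K\|$. Combining the two yields the estimate. ∎

**Lemma 5.2.** *The form $\rho$ is nondegenerate.*

*Proof.* Fix a unit vector $u$ in the plane. The form $\rho$ vanishes on both summands of $V=V^s(u)\oplus V^s(-u)$. So both components of an element of $\ker\rho$ lie in $\ker\rho$. It therefore suffices to show that any $J\in\ker\rho\cap V^s(u)$ is zero; the case of $-u$ is the same.

Let $x$ run over the circle of radius $r\ge1$, with angular parameter $\vartheta$. By (10), $\omega_{x,\partial_\vartheta}=r^2\rho+O(r)$. Since $\rho(J,\cdot)=0$, Lemma 5.1 gives
$$\|\partial_\vartheta J_x\|\le C\big(\|J_x-J\|+1/r\big).$$
By (9), $J_{ru}\to J$ as $r\to\infty$. Gronwall's inequality then gives $J_{-ru}\to J$. By (9) again, $J\in V^s(-u)$. Hence $J=0$. ∎

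The next lemma uses Carleman's unique continuation theorem; see [MS, §2.3]. It states that if a Lipschitz map $c$ from a connected open subset of $\mathbb C$ to $\mathbb C^l$ satisfies $|\bar\partial c|\le C|c|$ almost everywhere and vanishes on a nonempty open set, then $c\equiv0$.

**Lemma 5.3.** *For every nonempty open interval $\mathcal I$, the spaces $V^s((1,y))$, $y\in\mathcal I$, span $V$.*

*Proof.* Suppose that $\psi\in V^*$ vanishes on all of them. We show that $\psi=0$.

**Coordinates at infinity.** Write $x=(1/s,\,y/s)$ with $s>0$. Then (10) becomes
$$s^2\omega=\alpha\,ds+\beta\,dy,\qquad\alpha=-\omega_1-y\omega_2,\qquad\beta=\rho+s\omega_2 .$$
By Lemma 5.1, $\partial_s\Pi$ and $\partial_y\Pi$ are bounded for $0<s\le1$ and bounded $y$. So $\Pi$ has a locally Lipschitz extension to $s=0$. By (9), its kernel at $(0,y)$ is $V^s((1,y))$.

For all real $s,y$, define $\Psi\in\operatorname{End}V$ and $\sigma\in V$ by
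$$\beta(J,\cdot)=\alpha(\Psi J,\cdot),\qquad\alpha(\sigma,\cdot)=\psi .$$
For $s\ge0$, the space $\ker\Pi$ is Lagrangian for both $\alpha$ and $\beta$, so $\Psi$ preserves it. For $s>0$ and $J\in V_x$, the definition of $\Psi$ says that $\nabla_{\partial_y}J(x)=\nabla_{\partial_s}(\Psi J)(x)$. Here $\Psi J$ is regarded as a fixed element of $V_x$. By Lemma 5.1,
$$\partial_y\Pi=(\partial_s\Pi)\Psi(1-\Pi),\qquad\partial_s\Pi=(\partial_s\Pi)(1-\Pi).\tag{11}$$

**An equation with a spectral parameter.** Complexify $V$. For $\zeta\in\mathbb C$ put
$$Z_\zeta=\partial_y-\zeta\partial_s,\qquad\sigma_\zeta=(\Psi-\zeta)^{-1}\sigma,\qquad h_\zeta=\Pi\sigma_\zeta .$$
The last two are rational in $\zeta$. We have $(\beta-\zeta\alpha)(\sigma_\zeta,\cdot)=\psi$, and the form
$$\beta-\zeta\alpha=\rho+\zeta\omega_1+(s+\zeta y)\omega_2$$
is annihilated by $Z_\zeta$. Hence $Z_\zeta\sigma_\zeta=0$. With (11) we obtain, for $s>0$,
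$$Z_\zeta h_\zeta=(\partial_s\Pi)(\Psi-\zeta)(1-\Pi)\sigma_\zeta=(\partial_s\Pi)\big(\sigma-(\Psi-\zeta)h_\zeta\big).\tag{12}$$

For $s=0$ and $y\in\mathcal I$, the hypothesis on $\psi$ says that $\sigma$ lies in the Lagrangian subspace $\ker\Pi$. Since $\Psi$ preserves this subspace, $h_\zeta=0$ there.

**The eigenvalues of $\Psi$.** Let $\Delta(\zeta,\eta)$ be the square-free part of the polynomial $\det(\rho+\zeta\omega_1+\eta\omega_2)$. The eigenvalues of $\Psi$ are the roots of $\zeta\mapsto\Delta(\zeta,s+\zeta y)$. None of them is real. Indeed, by Lemma 5.2 and the remark after (10), every nontrivial real combination of $\rho,\omega_1,\omega_2$ is nondegenerate. The degree in $\zeta$ does not depend on the real point $(s,y)$, because $\omega_1+y\omega_2$ is nondegenerate.

The substitution $\eta=\zeta y$ is invertible where $\zeta\ne0$, and $\Delta(0,0)\ne0$. So $\Delta(\zeta,\zeta y)$ is a square-free polynomial in $(\zeta,y)$. Its roots in $\zeta$ are therefore simple for all but finitely many $y$. Choose such a value $y_0\in\mathcal I$.

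On a small disc $U\subset\mathbb R\times\mathcal I$ centered at $(0,y_0)$, the distinct eigenvalues $\lambda_1,\dots,\lambda_d$ of $\Psi$ are then smooth functions. Let $\lambda$ be one of them. Apply the vector field $Z_\lambda=\partial_y-\lambda\partial_s$ to the identity $\Delta(\lambda,s+\lambda y)=0$. This gives $(\partial_\zeta\Delta+y\,\partial_\eta\Delta)\,Z_\lambda\lambda=0$. Since the root is simple, $Z_\lambda\lambda=0$. Equivalently,
$$Z_\zeta(\zeta-\lambda)=(\zeta-\lambda)\,\partial_s\lambda.\tag{13}$$

**Unique continuation.** On $U^+=U\cap\{s\ge0\}$, expand in partial fractions:
$$h_\zeta=\sum_{i=1}^d\sum_{j=1}^{2m}c_{ij}\,(\zeta-\lambda_i)^{-j}.$$
Each $c_{ij}$ is the image under $\Pi$ of a smooth function on $U$. After shrinking $U$, each $c_{ij}$ is therefore Lipschitz on $U^+$. It is smooth for $s>0$ and zero for $s=0$.

Fix $i$ and put $\lambda=\lambda_i$. We show that $c_{ij}\equiv0$ by descending induction on $j$. Assume $c_{ij'}\equiv0$ for $j'>j$, and put $c=c_{ij}$. Compare the coefficients of $(\zeta-\lambda)^{-j}$ in (12), using (13) and $Z_\zeta=Z_\lambda-(\zeta-\lambda)\partial_s$. We get
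$$Z_\lambda c=j(\partial_s\lambda)\,c-(\partial_s\Pi)(\Psi-\lambda)\,c .$$
Extend $c$ by zero to $U$. The extension is Lipschitz and satisfies $|Z_\lambda c|\le C|c|$ almost everywhere. Since $\lambda$ is not real, $Z_\lambda$ is a nowhere vanishing multiple of $\bar\partial$ in suitable isothermal coordinates. Carleman's theorem gives $c\equiv0$.

Thus $h_\zeta\equiv0$ on $U^+$, and so $\Pi\sigma=-\lim_{\zeta\to\infty}\zeta h_\zeta=0$. Hence, for an open set of points $x$ in the plane, $\sigma\in V_x$, and $\psi=\alpha(\sigma,\cdot)$ vanishes on $V_x$. Any two of these spaces span $V$, so $\psi=0$. ∎

**Lemma 5.4.** *If $u,u'\in\mathbb R^k$ are linearly independent, then $V=V^s(u)\oplus V^s(u')$.*

*Proof.* Work in the plane spanned by $u$ and $u'$, with the $x_1$-axis along their bisector. Let $J\in V^s(u)\cap V^s(u')$. By convexity of $|J|$, we have $J\in V^s(u'')$ for every $u''$ between $u$ and $u'$. So $\rho(J,\cdot)$ vanishes on all these spaces. By Lemma 5.3, $J\in\ker\rho$. By Lemma 5.2, $J=0$. ∎

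**Proposition 5.5.** *There are a ball $D\subset S_oH$ about $v_0$ and a constant $C$ such that*
$$|Y(t)|\le Ct\,|Y'(0)|\tag{14}$$
*for all $v\in D$, all $t\ge0$, and all Jacobi fields $Y$ along $\gamma_v$ with $Y(0)=0$.*

*Proof.* Suppose not. Then there are $v_i\to v_0$ in $S_oH$, times $t_i$, and Jacobi fields $Y_i$ along $\gamma_{v_i}$ with
$$Y_i(0)=0,\qquad |Y_i'(0)|\le1,\qquad |Y_i(t_i)|/t_i\to\infty.$$
Necessarily $t_i\to\infty$. The part of $Y_i$ tangent to $F(v_i)$ has norm at most $t$, so we may assume that $Y_i$ is normal to $F(v_i)$.

Identify $F(v_i)$ with $\mathbb R^k$ by convergent orthonormal frames with $e_1=v_i$. Let $V^i$ and $\omega^i$ be its space of solutions and its Wronskian. By the smooth dependence noted after Lemma 3.2, we can identify each $V^i$ with $V$ in such a way that solutions converge smoothly on compact sets. The field $Y_i$ extends to an element $J_i\in V^i$ with $\|J_i\|\le C$. By (10), $\|\omega^i_{x,e_2}\|\le C(1+|x|)$ for $x\in\mathbb Re_1$.

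Put $x=t_ie_1$ and $x^\pm=x\pm t_ie_2$. The argument for (9) shows that
$$V^i_x\to V^s(e_1),\qquad V^i_{x^\pm}\to V^s(e_1\pm e_2).$$
By Lemma 5.4, for large $i$ we have $V^i=V^i_x\oplus V^i_{x^\pm}$, with uniformly bounded projections. So there are $K^\pm\in V^i_{x^\pm}$ with $K^\pm(x)=J_i(x)$ and $\|K^\pm\|\le C$.

The functions $|K^\pm|$ are convex and vanish at $x^\pm$. Therefore $\mp\langle\nabla_{e_2}K^\pm,K^\pm\rangle\ge|J_i(x)|^2/t_i$ at $x$. Adding these two inequalities gives
$$2|J_i(x)|^2/t_i\le\omega^i_{x,e_2}(K^-,K^+)\le Ct_i .$$
So $|Y_i(t_i)|=|J_i(x)|\le Ct_i$, a contradiction. ∎

## 6. Proofs of the rigidity results

**Proof of Theorem B.** If every flat $F(v)$, $v\in\mathcal U$, has a singular direction, then Proposition 4.2 gives alternative 1.

Otherwise, apply Proposition 5.5 to a vector $v_0\in\mathcal U$ whose flat has none, and take $D\subset\mathcal U$. By (14), the differential of $\exp_o$ is bounded on the convex cone over $D$. Since $\exp_o$ does not decrease distances, it is bi-Lipschitz there. Finally, the maps $B_u:V_0\to N_0$ form a $k$-dimensional space of $m\times m$ matrices whose nonzero members are invertible. This forces $k\le\mathrm{RH}(m)$ [ALP]. ∎

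We use the theorems of de Rham and Berger–Simons [KN, Si] in the following form: *if the holonomy group of $H$ is not transitive on the unit sphere and $n\geq2$, then $H$ is rigid.*

**Proof of Theorem A.** If $k=n$, then $H$ is Euclidean. So assume $k<n$. Let $\mathcal U$ be the set of regular unit vectors $v$ for which $\gamma_v(\infty)$ lies in the interior of $\Lambda$. This set is open and nonempty. Let $\mathcal C=\mathcal C(o,D)$ be the cone given by Theorem B.

Choose isometries $g_i$ with $g_io\to\gamma_v(\infty)$, where $v$ is the center of $D$. For each $r$, the ball $g_iB(o,r)$ lies in $\mathcal C$ for all large $i$.

Suppose alternative 1 holds. By the Ambrose–Singer theorem, the holonomy algebra of $H$ at $o$ is spanned by finitely many curvature operators, transported to $o$ along finitely many paths. It is therefore the holonomy algebra of some ball $B(o,r)$. This ball is isometric to an open subset of $\mathcal C$. So the holonomy group of $H$, which is connected, is conjugate to a subgroup of the holonomy group of $\mathcal C$. It is not transitive, and $H$ is rigid.

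Suppose alternative 2 holds, so that (14) holds. Let $\delta=d(o,\cdot)$, and let $Y$ be a nonzero Jacobi field as in (14) that is perpendicular to its geodesic. Since $|Y|$ is convex, (14) and (F2) give
$$|Y|'(t)\le C|Y'(0)|\le C|Y(t)|/t.$$
As $\nabla^2\delta(Y,Y)=|Y|\,|Y|'$, we obtain $0\le\nabla^2\delta\le C/\delta$ on $\mathcal C$.

The functions $\delta\circ g_i$ thus have unit gradient on any given ball for large $i$, and their Hessians tend to zero uniformly there. A subsequence of the gradients converges to a parallel unit vector field on $H$. By de Rham's theorem, $H$ is a product. ∎

**Proof of Corollary C.** We may assume $k<n$ and apply Theorem B. The angle at infinity satisfies
$$2\sin\big(\tfrac12\angle(\gamma_v(\infty),\gamma_{v'}(\infty))\big)=\lim_{t\to\infty}d(\gamma_v(t),\gamma_{v'}(t))/t$$
[BH, II.9.8]. So under alternative 2, a small closed ball in $D$ embeds bi-Lipschitzly in $\partial_TH$, and $\dim\partial_TH\ge n-1$. Each of the two hypotheses therefore excludes alternative 2, and alternative 1 holds.

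For an analytic metric, the holonomy algebra of any connected open subset equals that of $H$ [KN, II.10]. So $H$ is rigid.

The special cases follow because $\mathrm{RH}(m)=1$ for odd $m$, and $\mathrm{RH}(m)\le m$ always. If $n=5$, then either $n-k=3$ or $k>n/2$. ∎

## 7. Proof of Theorem D

The construction is in the spirit of Gromov's graph manifolds. We destroy each Euclidean direction of $\mathbb H^2\times\mathbb R^d$ in a separate region, in such a way that no geodesic visits more than two regions.

Let $d=n-2\ge3$. Choose pairwise disjoint closed half-planes $U_1,\dots,U_d\subset\mathbb H^2$. Let $r_i$ be the signed distance to $\partial U_i$, positive inside $U_i$. Choose a smooth function $\varphi$ with $\varphi=1$ on $(-\infty,0]$, with $\varphi''>0$ on $(0,\infty)$, and with $\varphi'$ and $\varphi''$ bounded. Put $f_i=\varphi\circ r_i$. On $H=\mathbb H^2\times\mathbb R^d$ consider the metric
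$$g=g_{\mathbb H^2}+\sum_{i=1}^df_i^2\,dt_i^2 .$$
It is complete because $f_i\ge1$. Write $H_i=U_i\times\mathbb R^d$.

**Curvature.** Near any point, at most one $f_i$ differs from $1$. So $H$ is locally the product of $\mathbb R^{d-1}$ with a warped product $\mathbb H^2\times_{f_i}\mathbb R$. The curvature operator of this warped product has eigenvalues
$$-1,\qquad-\frac{\varphi''(r_i)}{\varphi(r_i)},\qquad-\frac{\varphi'(r_i)\tanh r_i}{\varphi(r_i)}.$$
These are bounded and nonpositive. All three are negative in the interior of $H_i$. So $H$ is a Hadamard manifold of bounded curvature. The curvature operator of $H$ has rank $3$ in the interior of $H_i$ and rank $1$ outside $\bigcup_iH_i$. So $H$ is not symmetric.

**Rank.** Each hypersurface $\partial H_i$ is complete and totally geodesic, since $\partial U_i$ is a geodesic along which every $df_j$ vanishes. A geodesic of $H$ therefore lies in $\partial H_i$, misses it, or crosses it transversally exactly once. Hence a geodesic that meets $H_i$ has at least one of its two ends in $H_i$. The sets $H_i$ are disjoint, so a geodesic $\gamma$ meets at most two of them.

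The field $\partial_{t_i}$ is parallel on $H\setminus H_i$. So it is a parallel Jacobi field along $\gamma$ whenever $\gamma$ misses $H_i$. This gives at least $d-2$ parallel Jacobi fields. If $\dot\gamma$ is not in their span, then $\gamma$ has rank at least $d-1$. If $\dot\gamma$ is in their span, then $\gamma$ projects to a point of $\mathbb H^2$ and misses at least $d-1$ of the sets $H_i$. In both cases the rank is at least $d-1=n-3$.

**Holonomy.** Along curves in $\mathbb H^2\times\{0\}$, parallel transport preserves $T\mathbb H^2$ and each field $\partial_{t_i}/f_i$. In the interior of $H_i$, the curvature operators span $\mathfrak{so}(T\mathbb H^2\oplus\mathbb R\partial_{t_i})$. So the holonomy algebra contains these $d$ subalgebras, and together they generate $\mathfrak{so}(n)$. ∎
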